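\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsfonts, amsthm, amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ra}{\rightarrow}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\title{Non-vanishing of the $p$-adic Jacquet-Langlands functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F/\mb{Q}_p$ be unramified and $p \geq 3n-1$. We show by a local argument that Scholze's functor is non-zero on every admissible mod $p$ representation of $\GL_n(F)$ which has a spherical vector or, more generally, a small Serre weight. We then treat the transfer of spherical representations to the other inner forms of $\GL_n$.
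\end{abstract}

\maketitle

\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}
\tableofcontents

\section{Introduction}

\noindent Let $F$ be a $p$-adic field and $D$ the central division algebra over $F$ of invariant $1/n$. To an admissible mod $p$ representation $\pi$ of $\GL_n(F)$, Scholze \cite{sch} attaches admissible representations
$$\mc{S}^i(\pi) = H^i_{et}(\mb{P}^{n-1}_C, \mc{F}_{\pi})$$
of $D^{\times}$, with a commuting Galois action. They are expected to realize both the $p$-adic Langlands and the $p$-adic Jacquet-Langlands correspondences. For $\GL_2(\mb{Q}_p)$, Chojecki and Knight \cite{ck} use patching to compare this functor with one built from the Drinfeld tower. In general one would first like to know that the functor does not send $\pi$ to zero. This cannot be formal, since its $\ell$-adic counterpart kills the irreducible unramified principal series.

\medskip

\noindent The non-vanishing results in the literature rest on Shimura varieties or on the $p$-adic Langlands correspondence for $\GL_2(\mb{Q}_p)$; see \cite{sch}, \cite{pas}, \cite{hw}, \cite{dps} and \cite{lq}. Local methods have produced vanishing theorems (\cite{lu}, \cite{jl}, \cite{yi}, \cite{xi}) and a duality theorem, due to Hansen and Mann \cite{hm}. Hansen and Mann leave non-vanishing as a conjecture even for principal series of $\GL_2(F)$, and their lower bound for the Gelfand-Kirillov dimension holds only when the functor is non-zero. Our main theorem is a criterion for non-vanishing which is valid in every rank and depends only on the restriction of $\pi$ to $K = \GL_n(\mc{O}_F)$.

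\begin{theo}\label{theo:A}
Assume that $F/\mb{Q}_p$ is unramified. Let $\pi$ be an admissible representation of $\GL_n(F)$ over a finite field of characteristic $p$. If $\pi$ contains a small Serre weight (Definition \ref{defi:small}), then $\mc{S}^i(\pi) \neq 0$ for some $i \leq n-1$. This applies in each of the following cases.
\begin{enumerate}
\item $p \geq 3n-1$ and $\pi^K \neq 0$.
\item $F = \mb{Q}_p$ and $\pi$ contains $L(\mu)$ with $\mu_1 - \mu_n \leq p-3n+1$.
\item $\pi$ contains $\bigotimes_j L(\mu^{(j)})^{[j]}$, and there is one index $j$ for which $\mu^{(j)}_1 - \mu^{(j)}_n \leq p-4n+3$ and $\mu^{(j+1)}$ is regular.
\end{enumerate}
\end{theo}

\noindent The representation $\pi$ need not be irreducible or of global origin, and it may be supersingular. In (2) the weight may be as degenerate as we like. In (3) there is no condition at the remaining embeddings, so for fixed $n$ and $p \geq 4n-3$ the proportion of Serre weights that are covered tends to $1$ as $[F:\mb{Q}_p]$ grows. We prove a more precise version for families in Theorem \ref{theo:main}.

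\medskip

\noindent For the proof we place ourselves at the point of the Lubin-Tate tower whose Hodge-Tate period is the Gauss point of Drinfeld space. The Galois group of this point acts on $\mb{P}^{n-1}$ and fixes a point $o$. A Serre weight of $\pi$ gives a section near $o$, and multiplying it by the Cauchy kernel gives an equivariant class with support near $o$. We compute the restriction of this class to $o$ and find a non-zero multiple of a product of Kummer classes. Two ingredients come from earlier work. Lemma \ref{lemm:lattice} is an integral form, at one point, of Faltings' identification of the Hodge-Tate extension with the Faltings extension (\cite{fa1}, see also \cite{pan}). Our class is a local relative of the Eichler-Shimura maps that Rodr\'iguez Camargo \cite{rc} pulls back from the flag variety.

\medskip

\noindent The same method applies to the other inner forms. For $0<r<n$ let $G'$ be the inner form of $\GL_n(F)$ of invariant $r/n$. The sheaf $\mc{F}_{\pi}$ now lives on an open subset $X^a$ of a Grassmannian $X$ of dimension $r(n-r)$, and there are several ways to extend it to $X$. The next result holds for all of them. In particular it holds for the extension by zero, which computes cohomology with compact support.

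\begin{theo}\label{theo:B}
Assume that $F/\mb{Q}_p$ is unramified and $p > 3r(n-r)+1$. There is a complete algebraically closed field $C$ with the following property. If $\pi$ is a smooth mod $p$ representation with $\pi^K \neq 0$, and $\mc{F}$ is any $G'$-equivariant \'etale sheaf on $X$ extending $\mc{F}_{\pi}$, then $H^i_{et}(X_C, \mc{F} \otimes \mc{O}^+/p)$ is not almost zero for some $i \leq r(n-r)$.
\end{theo}

\noindent We do not settle whether Scholze's functor is non-zero on every non-zero admissible representation. Our argument gives nothing for ramified $F$ or small $p$. For $F = \mb{Q}_p$ it gives nothing outside the lowest alcove, because the multiple that we compute is then divisible by $p$.

\subsection{Notations}

From now on $p$ is odd, $n \geq 2$, and $F/\mb{Q}_p$ is unramified of degree $f$, with ring of integers $\mc{O}$ and residue field $\mb{F}_q$. We put $\breve{F} = W(\bar{\mb{F}}_q)[1/p]$ and let $C_0$ be its completed algebraic closure. The valuation is normalized by $v(p)=1$, and for $c \in \mb{Q}$ we write $p^c$ for an element of $C_0$ of valuation $c$. A module is almost zero if it is killed by the maximal ideal $\mf{m}$ of $\mc{O}_{C_0}$. We fix a compatible system $\epsilon = (1, \zeta_p, \ldots)$ of primitive $p$-power roots of unity.

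\medskip

\noindent A module $N$ over $\mc{O} \otimes_{\mb{Z}_p} W(\bar{\mb{F}}_q)$ splits as $\bigoplus_{j=0}^{f-1} N_j$, where $\mc{O}$ acts on $N_j$ through the $j$-th power of Frobenius. We use the same subscript for components of maps.

\medskip

\noindent Our coefficient field is a finite field $\mb{F}$, which we may enlarge so that it contains $\mb{F}_q$. A Serre weight is an irreducible smooth $\mb{F}$-representation of $K$. It has the form
$$\sigma = \bigotimes_{j \in \mb{Z}/f} L(\mu^{(j)})^{[j]}, \qquad 0 \leq \mu^{(j)}_i - \mu^{(j)}_{i+1} \leq p-1,$$
where $L(\mu)$ is the irreducible algebraic representation of highest weight $\mu$ and $[j]$ is the twist by $x \mapsto x^{p^j}$. We call $\mu$ regular if the integers $\mu_i - i$ are distinct modulo $p$.

\begin{defi}\label{defi:small}
The weight $\sigma$ is small if there is an index $j_0$ such that $\mu^{(j_0)}$ is regular and
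$$h := \frac{1}{q-1} \sum_{j=0}^{f-1} p^j \left(\mu^{(j_0+j)}_1 - \mu^{(j_0+j)}_n\right) < 1 - \frac{3(n-1)}{p-1}.$$
\end{defi}

\noindent This condition is invariant under twisting by characters and under duality. It is immediate in cases (1) and (2) of Theorem \ref{theo:A}. In case (3) take $j_0 = j+1$. The last term of the sum contributes at most $(p-4n+3)/(p-1)$ to $h$. The other terms contribute at most $(n-1)(p^{f-1}-1)/(q-1)$, which is less than $(n-1)/(p-1)$.

\section{The functors}

\subsection{Period maps.} We recall the construction, following \cite{sw} and \cite{sch}.

\medskip

Fix $0<r<n$ and put $r' = n-r$ and $d = rr'$. Let $\mb{H}$ be the isoclinic $p$-divisible $\mc{O}$-module over $\bar{\mb{F}}_q$ of dimension $r$ and $\mc{O}$-height $n$; here $\mc{O}$ acts on the Lie algebra through the structure map. Let $G'$ be its group of self-quasi-isogenies and $N$ its rational covariant Dieudonn\'e module. Let $\mc{M}_0$ be the generic fibre of the Rapoport-Zink space of $\mb{H}$, and let $\mc{M}_{\infty} \ra \mc{M}_0$ be the $K$-torsor of bases of the Tate module. The groups $\GL_n(F)$ and $G'$ act on $\mc{M}_{\infty}$ and the two actions commute.

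\medskip

For a $p$-divisible group $H$ we write $M(H)$ for the Lie algebra of its universal vector extension. It contains the Hodge filtration $\omega_{H^{\vee}}$, and there is the Hodge-Tate map $\alpha : T_pH \ra \omega_{H^{\vee}}$. Over a complete algebraically closed field, the linearization of $\alpha$ is surjective after inverting $p$, and its kernel is a Tate twist of the Lie algebra of $H$.

\medskip

Let $X$ be the Grassmannian of $r'$-planes in $N_0$. The position of $(\omega_{H^{\vee}})_0$ defines a separated \'etale map $\mc{M}_0 \ra X$, and $\mc{M}_{\infty}$ is a $\GL_n(F)$-torsor over its image $X^a$. A smooth representation $\pi$ therefore defines a $G'$-equivariant \'etale sheaf $\mc{F}_{\pi}$ on $X^a$. Its pullback to $\mc{M}_0$ is the sheaf attached to $\pi|_K$ and to the $K$-torsor $\mc{M}_{\infty}$. We normalize so that the standard representation of $\GL_n(\mb{F}_q)$ gives the $p$-torsion of the universal group. The opposite normalization replaces each Serre weight by its dual and does not affect our statements.

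\medskip

If $r=1$, then $G' = D^{\times}$, $X^a = X = \mb{P}^{n-1}$, and $\mc{M}_0$ is a disjoint union of open polydiscs over $\breve{F}$.

\begin{prop}[\cite{sch}, Theorem 3.2]\label{prop:scholze}
Let $r=1$, let $\pi$ be admissible, and let $C/\breve{F}$ be complete and algebraically closed. Then $\mc{S}^i(\pi) = H^i_{et}(X_C, \mc{F}_{\pi})$ is an admissible representation of $D^{\times}$ which does not depend on $C$, and the map
$$\mc{S}^i(\pi) \otimes_{\mb{F}_p} \mc{O}_C/p \ra H^i_{et}(X_C, \mc{F}_{\pi} \otimes_{\mb{F}_p} \mc{O}^+/p)$$
is an almost isomorphism.
\end{prop}

\subsection{A generic point.} Let $z_{ab}$, for $1 \leq a \leq r'$ and $1 \leq b \leq r$, be $d$ variables. Let $L$ be the completion of $C_0(z_{ab})$ for the Gauss norm. For the rest of the paper $C$ is the completed algebraic closure of $L$, and $G_L = \Gal(\bar{L}/L)$. Choose compatible systems $z_{ab}^{\flat}$ of $p$-power roots of the $z_{ab}$, and define $\chi_{ab} : G_L \ra \mb{Z}_p$ by $\gamma(z_{ab}^{\flat}) = \epsilon^{\chi_{ab}(\gamma)} z_{ab}^{\flat}$. Together these give a surjection $G_L \ra \Delta := \mb{Z}_p^d$. Let $\chi \in H^d(\Delta, \mb{F}_p)$ be the cup product of all the $\chi_{ab}$, and put $R = \mc{O}_L/p$.

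\begin{lemm}\label{lemm:kummer}
If $c \in \mc{O}_L$ and $v(c)<1$, then the class $c\chi \in H^d(G_L, \mc{O}_C/p)$ is not killed by $\mf{m}$.
\end{lemm}
\begin{proof}
Let $L_{\infty}$ be obtained from $L$ by adjoining all $p$-power roots of the $z_{ab}$. Its completion is perfectoid. By almost purity \cite{sch2}, the inflation map $H^d(\Delta, \mc{O}_{L_{\infty}}/p) \ra H^d(G_L, \mc{O}_C/p)$ is an almost isomorphism. The monomials in the $z_{ab}$ with exponents in $\mb{Z}[1/p] \cap [0,1)$ form an $R$-basis of $\mc{O}_{L_{\infty}}/p$ consisting of eigenvectors for $\Delta$. Hence $H^d(\Delta, R) = R\chi$ is a direct summand of $H^d(\Delta, \mc{O}_{L_{\infty}}/p)$.
\end{proof}

\begin{prop}\label{prop:point}
There is a point $m \in \mc{M}_{\infty}(C)$, given by a $p$-divisible group $H$ over $\mc{O}_C$ with a basis $e_1, \ldots, e_n$ of $T = T_pH$, such that the kernel of $\alpha_0$ on $T \otimes_{\mc{O}} C$ is spanned by the vectors
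$$e_{r'+b} + \sum_a z_{ab} e_a, \qquad 1 \leq b \leq r.$$
There is a continuous homomorphism $G_L \ra G'$ such that the Galois action on $\mc{M}_{\infty, C}$, twisted by this homomorphism, fixes $m$.
\end{prop}
\begin{proof}
The kernel of $\alpha_0$ defines the Hodge-Tate period map from $\mc{M}_{\infty}$ to the Grassmannian of $r$-planes in $F^n$. By \cite[Theorems B and 7.2.3]{sw} it is a pro-\'etale $G'$-torsor over the basic Newton stratum. Both claims follow once we know that the Gauss point, which is our $L$-point, lies in this stratum.

For $r=1$ the stratum is Drinfeld space and this is clear. In general, the stratum of the Gauss point contains all its specializations, so it has Krull dimension $d$. By \cite[Proposition 4.2.23]{cs} every non-basic stratum has dimension less than $d$.
\end{proof}

\noindent From now on $G_L$ acts on $\mc{M}_{\infty,C}$, $\mc{M}_{0,C}$ and $X_C$ by this twisted action. It acts semilinearly on $H$ and fixes the $e_i$. The image $o \in X(C)$ of $m$ is a fixed point, and the stalk of $\mc{F}_{\pi}$ at $o$ is $\pi$ with the trivial action of $G_L$.

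\medskip

\noindent Any $G'$-equivariant \'etale sheaf on $X$ pulls back to a $G_L$-equivariant sheaf on $X_C$, in the sense of \cite[Section 2]{sch}. For a $G_L$-equivariant sheaf $\mc{G}$ we regard $R\Gamma(X_C, \mc{G})$ as a complex of discrete $G_L$-modules. The Hochschild-Serre spectral sequence gives
$$\mb{H}^d(\mc{G}) := H^d(G_L, R\Gamma(X_C, \mc{G}))$$
a functorial filtration with $d+1$ graded pieces. They are subquotients of the groups $H^{d-i}(G_L, H^i_{et}(X_C, \mc{G}))$ for $0 \leq i \leq d$.

\section{Hodge-Tate periods}

In this section we describe the action of $G_L$ near $o$ in coordinates. We then find a large polydisc around $o$ on which $\mc{F}_{\pi}$ depends only on $\pi|_K$.

\medskip

Put $M = M(H)$, and let $\mb{M}$ be the value of the covariant Dieudonn\'e crystal of $H$ on $\theta: A_{cris} \ra \mc{O}_C$. An element of $T$ is a morphism $\mb{Q}_p/\mb{Z}_p \ra H$, so we get a $G_L$-equivariant and Frobenius-equivariant map
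$$\iota : T \otimes_{\mb{Z}_p} A_{cris} \ra \mb{M}.$$
It reduces to $\alpha$ along $\theta$. By Cartier duality it is injective and its cokernel is killed by $t = \log[\epsilon]$ (see \cite[Theorem 7]{fa2}).

\medskip

Let $\xi = ([\epsilon]-1)/([\epsilon^{1/p}]-1)$. This element is fixed by $G_L$ and is a basis of $\Fil^1 A_{cris}/\Fil^2 A_{cris}$ over $\mc{O}_C$. Modulo $\Fil^2 A_{cris}$ we have $t \equiv (\zeta_p-1)\xi$ and $[\epsilon]^c - 1 \equiv c(\zeta_p-1)\xi$ for $c \in \mb{Z}_p$.

\medskip

Put $\tilde{z}_b = e_{r'+b} + \sum_a [z_{ab}^{\flat}] e_a$. By Proposition \ref{prop:point}, $\iota_0(\tilde{z}_b)$ lies in $\Fil^1 A_{cris} \cdot \mb{M}_0$. We define elements $x_a, y_b \in M_0$ by
$$x_a = \alpha_0(e_a), \qquad \iota_0(\tilde{z}_b) \equiv \xi y_b \mod \Fil^2 A_{cris} \cdot \mb{M}_0.$$
The $x_a$ form a basis of $(\omega_{H^{\vee}})_0[1/p]$. Let $E_0 \subset M_0$ be the $\mc{O}_C$-span of the $x_a$ and the $y_b$. For $j \neq 0$, let $E_j \subset M_j$ be the $\mc{O}_C$-span of the $G_L$-invariant vectors $\alpha_j(e_1), \ldots, \alpha_j(e_n)$.

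\begin{lemm}\label{lemm:lattice}
We have $(\zeta_p-1)M_j \subset E_j \subset M_j$ for every $j$. For $\gamma \in G_L$,
$$\gamma x_a = x_a, \qquad \gamma y_b = y_b + (\zeta_p-1) \sum_a \chi_{ab}(\gamma) z_{ab} x_a.$$
\end{lemm}
\begin{proof}
The formula for $\gamma y_b$ follows from $\gamma \tilde{z}_b = \tilde{z}_b + \sum_a ([\epsilon]^{\chi_{ab}(\gamma)} - 1)[z_{ab}^{\flat}] e_a$.

Let $g \in \mb{M}_0$ and write $tg = \iota_0(\sum_a c_a e_a + \sum_b c_b' \tilde{z}_b)$ with $c_a, c_b' \in A_{cris}$. Applying $\theta$ gives $\sum_a \theta(c_a) x_a = 0$, so all $c_a$ lie in $\Fil^1 A_{cris}$. We reduce modulo $\Fil^2 A_{cris}$ and divide by $\xi$. This shows that $(\zeta_p-1)$ times the image of $g$ in $M_0$ lies in $E_0$. For $j \neq 0$ the $\alpha_j(e_i)$ are linearly independent and the same argument applies.
\end{proof}

\noindent For Serre weights we will need the exact index of $E_j$. Let $c_j$ be the valuation of the determinant of the inclusion $E_j \subset M_j$.

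\begin{lemm}\label{lemm:det}
If $r=1$ and $p>n+1$, then $c_j = p^j/(q-1)$ for $0 \leq j < f$.
\end{lemm}
\begin{proof}
By Lemma \ref{lemm:lattice} we have $0 \leq c_j \leq n/(p-1) < 1$, so it suffices to compute $c_j$ modulo $\mb{Z}$.

The quasi-isogeny identifies $\mb{M}[1/p]$ with $N \otimes B_{cris}^+$. We normalize Frobenius $\varphi$ on $N$ so that it fixes $\iota(T)$, and choose a basis $\nu$ of $\det N_0$ with $\varphi^f \nu = p^{-1}\nu$. Then $\nu_j = \varphi^j \nu$ is a basis of $\det N_j$. On a component of $\mc{M}_0$, compare $\nu_j$ with a generator of $\det M(H^{univ})_j$. The ratio is an invertible function on an open polydisc, so its valuation is constant, and it is an integer at the centre. Thus $\det M_j$ is generated by $\nu_j$ up to an integral power of $p$.

Write $\iota_0(e_1) \wedge \cdots \wedge \iota_0(e_n) = \delta \nu$. Then $\delta$ is a non-zero element of $(B_{cris}^+)^{\varphi^f = p}$ with $\theta(\delta) = 0$, and the corresponding wedge product for $\iota_j$ is $\varphi^j(\delta)\nu_j$. Modulo $\mb{Z}$ we obtain
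$$c_0 \equiv v(\theta(\delta/\xi)), \qquad c_j \equiv v(\theta(\varphi^j \delta)) \quad (0<j<f).$$

By \cite[Chapter 4]{ff} we can write $\delta = \sum_{k \in \mb{Z}} p^{-k}[s^{q^k}]$ with $s$ in the maximal ideal of $\mc{O}_{C^{\flat}}$. Since $\theta(\delta)=0$, the strictly convex sequence $q^k v(s) - k$ attains its minimum twice. After multiplying $\delta$ by an integral power of $p$, this means that $v(s) = 1/(q-1)$. For $0<j<f$ the sequence $p^j q^k/(q-1) - k$ has its only minimum at $k=0$. Hence $c_j \equiv p^j/(q-1)$.

Finally $\prod_{j=0}^{f-1} \varphi^j \delta$ lies in $(B_{cris}^+)^{\varphi = p} \cap \ker \theta = \mb{Q}_p t$. Therefore $\sum_j c_j \equiv 1/(p-1)$, which gives $c_0 \equiv 1/(q-1)$.
\end{proof}

\noindent Fix $\eta \in \mc{O}_{C_0}$ with $v(\eta) > 2/(p-1)$, and put $\varpi = (\zeta_p-1)\eta$. Thus $v(\varpi)$ can be any rational number greater than $3/(p-1)$. Let $w$ be an $r \times r'$ matrix of variables and $A = \mc{O}_C\langle w \rangle$. We view $x = (x_a)$ and $y = (y_b)$ as row vectors and put
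$$u = x + \eta\, y\, w.$$
The entries of $u$ span a family of $r'$-planes in $M_0[1/p] = N_0 \otimes C$. This identifies the closed unit polydisc in $w$ with an affinoid $B \subset X_C$ whose centre is $o$.

\medskip

\noindent For $\gamma \in G_L$ let $\kappa = \kappa(\gamma)$ be the $r' \times r$ matrix with entries $\varpi z_{ab} \chi_{ab}(\gamma)$. Lemma \ref{lemm:lattice} says that $\gamma x = x$ and $\gamma(\eta y) = \eta y + x\kappa$. Since $\kappa \equiv 0$ modulo $\mf{m}$, the affinoid $B$ is stable under $G_L$. The group $G_L$ preserves the tautological bundle, so $\gamma(u) = u(1 + \kappa\gamma(w))$. Comparing the coefficients of $y$ we find
\begin{equation}\label{eq:action}
\gamma(w) = w(1-\kappa w)^{-1}, \qquad \gamma(u) = u(1-\kappa w)^{-1}.
\end{equation}

\begin{prop}\label{prop:disc}
The inclusion $B \subset X_C$ lifts to a $G_L$-equivariant map $B \ra \mc{M}_{0,C}$. It is given by a $p$-divisible $\mc{O}$-module $\mc{H}$ over $A$ whose fibre at $w=0$ is $H$, and $M(\mc{H}) = M \otimes_{\mc{O}_C} A$.
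\end{prop}
\begin{proof}
Consider the endomorphism of $\bigoplus_j E_j \otimes A$ which sends $x$ to $\eta y w$ and kills $y$ and the $E_j$ for $j \neq 0$. Let $\mf{a} \subset A$ be the ideal generated by $\eta/(\zeta_p-1)$. By Lemma \ref{lemm:lattice} this endomorphism maps $M \otimes A$ into $\mf{a}(M \otimes A)$. Adding the identity gives an automorphism $g$ of $M \otimes A$ which commutes with $\mc{O}$ and is trivial modulo $\mf{a}$.

Thus $g(\omega_{H^{\vee}} \otimes A)$ is an $\mc{O}$-stable direct summand lifting the Hodge filtration of $H \otimes A/\mf{a}$. The generator of $\mf{a}$ has valuation greater than $1/(p-1)$, so $\mf{a}$ has topologically nilpotent divided powers. Grothendieck-Messing theory \cite{me} now gives $\mc{H}$. It inherits a quasi-isogeny from $H$ modulo $\mf{a}$, and its period is the span of $g(x) = u$.

A lift of the connected space $B$ along a separated \'etale map is determined by its value at $o$. That value is fixed by $G_L$, so the lift is equivariant.
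\end{proof}

\noindent We now explain how sections over $B$ produce global classes. Let $\bar{X}$ be the Grassmannian over $R$ of $r'$-planes in the free module with basis $(x, \eta y)$. The matrices $\kappa$ define an $R$-linear action of $\Delta$ on $\bar{X}$. It is trivial on the underlying topological space, because $\varpi$ is nilpotent in $R$. Let $U_0 = \Spec R[w], U_1, U_2, \ldots$ be the Pl\"ucker charts of $\bar{X}$. The $U_i$ with $i>0$ cover the complement of the origin $w=0$.

\medskip

\noindent Let $\mc{V}$ be a finite free $R[w]$-module with a discrete semilinear action of $\Delta$. We define a complex of $\Delta$-modules by
$$C^k(\mc{V}) = \bigoplus_{0<i_1< \cdots <i_k} \mc{V}(U_0 \cap U_{i_1} \cap \cdots \cap U_{i_k}),$$
with the \v{C}ech differential. It computes the local cohomology of $\mc{V}$ at the origin. Projection to $C^0(\mc{V}) = \mc{V}$, followed by evaluation at the origin, gives a map
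$$\ev : H^d(\Delta, C^{\bullet}(\mc{V})) \ra H^d(\Delta, \mc{V}/(w)).$$

\begin{prop}\label{prop:factor}
Let $\mc{G}$ be a $G_L$-equivariant \'etale sheaf of $\mc{O}^+/p$-modules on $X_C$, and let $\beta : \mc{V} \ra \mc{G}(B)$ be $R[w]$-linear and $G_L$-equivariant. There is a map
$$\beta_* : H^d(\Delta, C^{\bullet}(\mc{V})) \ra \mb{H}^d(\mc{G}),$$
functorial in $(\mc{G}, \beta)$, with the following property. The restriction of $\beta_*(c)$ to $o$ is the image of $\ev(c)$ in $H^d(G_L, \mc{G}_o)$ under inflation and $\beta$.
\end{prop}
\begin{proof}
Let $B = B_0, B_1, B_2, \ldots$ be the tubes in $X_C$ of the Pl\"ucker charts. They form a cover by $G_L$-stable affinoids. The alternating \v{C}ech complex of $\mc{G}$ for this cover maps equivariantly to $R\Gamma(X_C, \mc{G})$.

The terms indexed by sets containing $0$ form a subcomplex, and $\beta$ extends by linearity to a map from $C^{\bullet}(\mc{V})$ to this subcomplex. This defines $\beta_*$. The point $o$ lies in no $B_i$ with $i>0$. Hence restriction to $o$ is given on the \v{C}ech complex by projection to $\mc{G}(B)$ followed by passage to the stalk.
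\end{proof}

\section{Small weights}

In this section $r=1$, so that $d = n-1$. We drop the index $b$ and write $z_1, \ldots, z_d$ and $w_1, \ldots, w_d$. We prove the following refinement of Theorem \ref{theo:A}.

\begin{theo}\label{theo:main}
Let $\pi$ be an admissible $\mb{F}$-representation of $\GL_n(F)$ and let $\sigma$ be a small Serre weight. Let $I \subset \End_{\GL_n(F)}(\pi)$ be the ideal of endomorphisms which act by zero on $\mc{S}^i(\pi)$ for all $i \leq n-1$. Then $I^n$ kills $\Hom_K(\sigma, \pi)$.
\end{theo}

\noindent If these $\mc{S}^i(\pi)$ all vanish, then $I$ contains the identity and $\Hom_K(\sigma,\pi) = 0$. This is Theorem \ref{theo:A}.

\medskip

\noindent We begin with some normalizations. Choose the embedding $\mb{F} \ra \bar{\mb{F}}_q$ so that, after relabelling, the index $j_0$ of Definition \ref{defi:small} is $0$. This makes $\mc{O}^+/p$ an $\mb{F}$-algebra. Twisting $\pi$ by a character twists $\mc{F}_{\pi}$ by a local system of rank one on $\mb{P}^{n-1}_C$, which is constant. So we may assume that
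$$\sigma^{\vee} = \bigotimes_{j=0}^{f-1} L(\lambda^{(j)})^{[j]} \qquad \textrm{with } \lambda^{(j)}_n = 0.$$
Then $h = \sum_j c_j \lambda^{(j)}_1$ by Lemma \ref{lemm:det}. We write $\lambda$ for $\lambda^{(0)}$. Since $\lambda$ is regular, the integer
$$P = \prod_{k=1}^{d} (\lambda_k + n-k)$$
is prime to $p$. Since $\sigma$ is small, we can choose $\eta$ so that
\begin{equation}\label{eq:budget}
h + d\, v(\varpi) < 1.
\end{equation}

\medskip

\noindent For a partition $\mu$ let $\mb{S}_{\mu}$ be the Schur functor of \cite{abw} with highest weight $\mu$. It takes finite free modules to finite free modules and commutes with base change. It is a functorial quotient of a tensor product of $\mu_1$ exterior powers, one for each column of $\mu$. An ordered basis $b_1, b_2, \ldots$ determines a highest weight vector, namely the image of the tensor product of the vectors $b_1 \wedge \cdots \wedge b_k$, where $k$ runs over the column lengths. Over a field this vector lies in the socle $L(\mu)$.

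\medskip

\noindent Let $Q_0$ be the free $A$-module with basis $u_1, \ldots, u_d$. For $j \neq 0$ let $Q_j = E_j \otimes A$, with basis $\alpha_j(e_1), \ldots, \alpha_j(e_n)$. Put $\mc{W} = \bigotimes_j \mb{S}_{\lambda^{(j)}}(Q_j)$. The bases identify $\mc{W}^{\vee}$ with $A \otimes_{\mb{Z}} V$, where
$$V = \mb{S}_{\lambda}(\mb{Z}^d)^{\vee} \otimes \bigotimes_{j \neq 0} \mb{S}_{\lambda^{(j)}}(\mb{Z}^n)^{\vee}.$$
We let $\GL_d$ act on $V$ through the first factor. By (\ref{eq:action}), an element $\gamma \in G_L$ acts on $1 \otimes V$ through the matrix $(1-\kappa w)^{-1}$. Hence $\mc{V} = R[w] \otimes V$ is a $G_L$-stable submodule of $\mc{W}^{\vee}/p$ on which $G_L$ acts through $\Delta$. The action on $\mc{V}/(w)$ is trivial.

\medskip

\noindent Let $v_0 \in V$ be the linear form which takes the value $1$ on the tensor product of the highest weight vectors and vanishes on all other weight spaces of each factor. For the standard basis $E_{ij}$ of $\mf{gl}_d$ we have
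\begin{equation}\label{eq:lowest}
E_{kk} v_0 = -\lambda_k v_0, \qquad E_{ij} v_0 = 0 \quad \textrm{for } i>j.
\end{equation}
Let $\ell \in \sigma^{\vee}$ be the tensor product of the highest weight vectors for the basis $e_1, \ldots, e_n$. Let $\mc{F}_{\sigma}$ be the local system on $B$ attached to $\sigma$ and to the $p$-torsion of $\mc{H}$. Its stalk at $o$ is $\sigma$.

\begin{lemm}\label{lemm:section}
There is a $G_L$-equivariant $R[w]$-linear map
$$\beta : \mc{V} \ra H^0(B, \mc{F}_{\sigma} \otimes_{\mb{F}} \mc{O}^+/p)$$
such that the value of $\beta(v_0)$ at $o$ pairs with $\ell$ to give $p^h$.
\end{lemm}
\begin{proof}
Put $\omega_j = (\omega_{\mc{H}^{\vee}})_j \subset M_j \otimes A$. This is a free $A$-module with $\omega_j[1/p] = Q_j[1/p]$. By the theory of elementary divisors, $p^{c_j} \bigwedge^k M_j \subset \bigwedge^k E_j$ for every $k$. As $Q_j$ is a direct summand of $E_j \otimes A$, it follows that $p^{c_j} \bigwedge^k \omega_j \subset \bigwedge^k Q_j$. We apply this once for each column of each $\lambda^{(j)}$. It shows that multiplication by $p^h$ maps $\bigotimes_j \mb{S}_{\lambda^{(j)}}(\omega_j)$ into $\mc{W}$.

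Let $\mb{T}$ be the \'etale sheaf $\mc{H}[p]$ on $B$. The Hodge-Tate map has components $\mb{T}^{[j]} \otimes \mc{O}^+/p \ra \omega_j \otimes \mc{O}^+/p$. We obtain equivariant maps
$$\mc{F}_{\sigma}^{\vee} \otimes \mc{O}^+/p \ra \bigotimes_j \mb{S}_{\lambda^{(j)}}(\mb{T}^{[j]} \otimes \mc{O}^+/p) \ra \bigotimes_j \mb{S}_{\lambda^{(j)}}(\omega_j) \otimes \mc{O}^+/p \xrightarrow{p^h} \mc{W} \otimes \mc{O}^+/p,$$
and we take $\beta$ to be the transpose of the composite.

The columns of the $\lambda^{(j)}$ have length at most $d$. At $o$, the Hodge-Tate maps send $e_1, \ldots, e_d$ to the first $d$ basis vectors of $Q_j$. So the composite sends $\ell$ to $p^h$ times the tensor product of the highest weight vectors.
\end{proof}

\noindent The next lemma is the main computation. The class that it produces is the Cauchy kernel $v_0/(w_1 \cdots w_d)$.

\begin{lemm}\label{lemm:cauchy}
There is a class $c \in H^d(\Delta, C^{\bullet}(\mc{V}))$ with
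$$\ev(c) = \pm P\, \varpi^d z_1 \cdots z_d \; v_0 \otimes \chi.$$
\end{lemm}
\begin{proof}
By (\ref{eq:action}), $\Delta$ multiplies each $w_i$ by a unit of $R[w]$. Hence the Koszul complex
$$\mc{V} \ra \bigoplus_i w_i^{-1} \mc{V} \ra \cdots \ra (w_1 \cdots w_d)^{-1} \mc{V}$$
is a $\Delta$-stable subcomplex of $C^{\bullet}(\mc{V})$. For $0 \leq k \leq d$, let $\mc{V}_k$ be the quotient of $(w_{k+1} \cdots w_d)^{-1} \mc{V}$ by the ideal $(w_{k+1}, \ldots, w_d)$. Thus
$$\mc{V}_k = (w_{k+1} \cdots w_d)^{-1} R[w_1, \ldots, w_k] \otimes V,$$
and we have exact sequences of $\Delta$-modules
$$0 \ra \mc{V}_k \ra w_k^{-1} \mc{V}_k \ra \mc{V}_{k-1} \ra 0,$$
with connecting maps $\partial_k$.

The Koszul complex is quasi-isomorphic to $\mc{V}_0[-d]$, and $\Delta$ acts trivially on $\mc{V}_0$. So the element $b_0 = v_0/(w_1 \cdots w_d)$ of $\mc{V}_0$ defines a class $c$. We factor the projection from the Koszul complex to $\mc{V}_d = \mc{V}$ by removing one variable at a time. This shows that the image of $c$ in $H^d(\Delta, \mc{V})$ is $\pm \partial_d \cdots \partial_1(b_0)$.

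\medskip

Let $\gamma_1, \ldots, \gamma_d$ be the standard basis of $\Delta$. The cohomology of a discrete $R[\Delta]$-module $Y$ is computed by the complex $Y \otimes \bigwedge(\varepsilon_1, \ldots, \varepsilon_d)$ with differential $\sum_i (\gamma_i - 1)\, \varepsilon_i \wedge$. In it, $\varepsilon_1 \wedge \cdots \wedge \varepsilon_d$ represents $\pm\chi$.

We grade all our modules by total degree in $w$. If $g$ is a Laurent monomial of degree $e$ and $v \in V$, then (\ref{eq:action}) gives
\begin{equation}\label{eq:firstorder}
(\gamma_i - 1)(gv) = \varpi z_i\, g \sum_j w_j (E_{ij} + e\,\delta_{ij}) v + (\textrm{terms of degree} \geq e+2).
\end{equation}
We claim that $\partial_k \cdots \partial_1(b_0)$ is represented by a cocycle $b_k$ with values in $\mc{V}_k$ whose component of degree $k-d$, the lowest possible, is
$$\pm \prod_{i=1}^{k} \big( \varpi z_i (\lambda_i + n-i) \big) \cdot \frac{v_0}{w_{k+1} \cdots w_d} \otimes \varepsilon_1 \wedge \cdots \wedge \varepsilon_k.$$
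This holds for $k=0$. Given $b_{k-1}$, we lift it to a cochain with values in $w_k^{-1}\mc{V}_k$ by keeping the same monomials, and we let $b_k$ be the differential of this lift. By (\ref{eq:firstorder}), the component of $b_k$ of degree $k-d$ comes only from the lowest component of $b_{k-1}$, for which $e = -(n-k)$.

Only the terms with $i \geq k$ survive the exterior product, and only those with $j \leq k$ are non-zero in $w_k^{-1}\mc{V}_k$. Among these, the terms with $i>j$ vanish by (\ref{eq:lowest}). The remaining term $i=j=k$ contributes the factor $-\varpi z_k (\lambda_k + n-k) w_k$. This proves the claim, and the case $k=d$ is the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Put $\mc{G} = \mc{F}_{\pi} \otimes_{\mb{F}} \mc{O}^+/p$. It is a direct summand of $\mc{F}_{\pi} \otimes_{\mb{F}_p} \mc{O}^+/p$. By Proposition \ref{prop:scholze}, $\mf{m} I$ kills $H^i_{et}(X_C, \mc{G})$ for $i \leq d$. The Hochschild-Serre filtration has $d+1 = n$ steps and $\mf{m}^n = \mf{m}$. Hence $\mf{m} I^n$ kills $\mb{H}^d(\mc{G})$.

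Let $\psi \in \Hom_K(\sigma, \pi)$. By Proposition \ref{prop:disc} it induces an equivariant map $\mc{F}_{\sigma} \ra \mc{F}_{\pi}|_B$. With $\beta$ and $c$ as in Lemmas \ref{lemm:section} and \ref{lemm:cauchy}, Proposition \ref{prop:factor} gives a class
$$c(\psi) = (\psi\beta)_*(c) \in \mb{H}^d(\mc{G}),$$
and $c(\phi\psi) = \phi\, c(\psi)$ for every $\phi \in \End_{\GL_n(F)}(\pi)$.

Suppose that $\psi \neq 0$. Then $\psi$ is injective, so $\ell$ extends to a linear form on $\pi$. As $G_L$ acts trivially on the stalk $\pi$, this form gives an equivariant map $\mc{G}_o = \pi \otimes_{\mb{F}} \mc{O}_C/p \ra \mc{O}_C/p$. We restrict $c(\psi)$ to $o$ and apply this map. The result is
$$\pm P\, z_1 \cdots z_d\, p^h \varpi^d\, \chi \in H^d(G_L, \mc{O}_C/p).$$
The coefficient has valuation less than $1$ by (\ref{eq:budget}). By Lemma \ref{lemm:kummer}, $c(\psi)$ is not killed by $\mf{m}$.

Now let $\phi \in I^n$ and let $\psi$ be arbitrary. Then $c(\phi\psi)$ is killed by $\mf{m}$, and therefore $\phi\psi = 0$.
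\end{proof}

\noindent Hansen and Mann call $\pi$ Cohen-Macaulay if exactly one of its higher smooth duals is non-zero. For such $\pi$ they prove that either all $\mc{S}^i(\pi)$ vanish or the inequality below holds (\cite[Theorem 1.6]{hm}). Theorem \ref{theo:A} excludes the first possibility.

\begin{coro}
Let $\pi$ be admissible and Cohen-Macaulay, and suppose that it contains a small Serre weight. Then the Gelfand-Kirillov dimensions satisfy
$$\max_i \dim \mc{S}^i(\pi) \geq \dim \pi - (2n-2).$$
\end{coro}

\section{Other inner forms}

In this section $r$ is arbitrary and we prove Theorem \ref{theo:B}. For $1<r<n-1$ the coordinate hyperplanes are no longer stable under $\Delta$, so the induction in Lemma \ref{lemm:cauchy} is not available. We use a Chern class instead.

\begin{lemm}\label{lemm:chern}
Assume that $p>d$. There is a class $c \in H^d(\Delta, C^{\bullet}(R[w]))$ such that $\ev(c)$ is $\varpi^d \chi$ times a unit of $R$.
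\end{lemm}

\noindent The proof has two steps. First we identify $\ev(c)$ with the restriction to the origin of the fundamental class of $\bar{X}$. Then we compute this restriction.

\begin{proof}
Since $\Delta$ acts trivially on the topological space of $\bar{X}$, equivariant coherent sheaves are sheaves of $\Delta$-modules. We write $H^*_{\Delta}$ for equivariant cohomology, and $H^*_{\Delta,0}$ for equivariant cohomology with support at the origin. In particular $H^*_{\Delta,0}(\mc{O}) = H^*(\Delta, C^{\bullet}(R[w]))$. Let $\Omega^i = \Omega^i_{\bar{X}/R}$. By (\ref{eq:action}), $\Delta$ acts trivially on the cotangent space at the origin. We trivialize the fibre of $\Omega^d$ there by the wedge product $dw$ of the $dw_{ba}$.

\medskip

The local cohomology of a line bundle at the origin is concentrated in degree $d$. Its submodule killed by $(w)$ is canonically the fibre of the line bundle tensored with the determinant of the tangent space. So the fractions $1/\prod w_{ba}$ and $dw/\prod w_{ba}$ are $\Delta$-invariant. They define classes
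$$c \in H^d_{\Delta,0}(\mc{O}), \qquad c' \in H^d_{\Delta,0}(\Omega^d).$$
We have $R\Gamma(\bar{X}, \mc{O}) = R$. Hence the image of $c$ in $H^d_{\Delta}(\bar{X}, \mc{O})$ is pulled back from $H^d(\Delta, R)$, and it equals the pullback of $\ev(c)$. We also have $R\Gamma(\bar{X}, \Omega^d) = R[-d]$, generated by the class of a point. Hence $H^*_{\Delta}(\bar{X}, \Omega^d)$ is free over $H^*(\Delta, R)$ on the image $\tau$ of $c'$. Let $\tau_0 \in H^d(\Delta, R)$ be the restriction of $\tau$ to the origin.

Multiplication by $c$ is a map $\Omega^d(U_0) \ra H^d_0(\Omega^d)$. It factors through the fibre at the origin and sends $dw$ to $c'$. Therefore $c \cup \tau = \pm \tau_0 \cup c'$ in $H^{2d}_{\Delta,0}(\Omega^d)$. Forgetting supports gives $\ev(c) \cup \tau = \pm \tau_0 \cup \tau$, and so
$$\ev(c) = \pm \tau_0.$$

\medskip

It remains to compute $\tau_0$. The determinant of the tautological bundle has a class in $H^1_{\Delta}(\bar{X}, \mc{O}^{\times})$. Let $\vartheta \in H^1_{\Delta}(\bar{X}, \Omega^1)$ be its image under $d\log$. In the group $H^d_{\Delta}(\bar{X}, \Omega^d) = H^d(\bar{X}, \Omega^d)$ we have $\vartheta^d = \pm \deg(X)\, \tau$, where $\deg(X)$ is the degree of the Pl\"ucker embedding. By the hook length formula $\deg(X)$ divides $d!$, so it is prime to $p$.

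By (\ref{eq:action}), the restriction of $\vartheta$ to $U_0$ is given up to sign by the cocycle $\gamma \mapsto d\log \det(1-\kappa w)$. At the origin this becomes
$$\pm \tr(\kappa \cdot (dw_{ba})) = \pm \varpi \sum_{a,b} z_{ab}\, \chi_{ab} \otimes dw_{ba}.$$
The $d$ summands commute with each other and have square zero. Taking the $d$-th power gives
$$\deg(X)\, \tau_0 = \pm\, d!\; \varpi^d \prod_{a,b} z_{ab} \cdot \chi,$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:B}]
Let $C$ be the field of Section 2. Since $3d < p-1$, we can choose $\eta$ with $d\, v(\varpi) < 1$. Put $\mc{G} = \mc{F} \otimes_{\mb{F}_p} \mc{O}^+/p$.

By Proposition \ref{prop:disc}, $B$ is contained in $X^a_C$, and a non-zero vector of $\pi^K$ defines a $G_L$-invariant section of $\mc{F}$ over $B$. This section gives an equivariant map $\beta : R[w] \ra \mc{G}(B)$. Consider the class $\beta_*(c) \in \mb{H}^d(\mc{G})$, with $c$ as in Lemma \ref{lemm:chern}. We restrict it to $o$ and apply a linear form $\pi \ra \mb{F}_p$ which takes the value $1$ on our vector. By Proposition \ref{prop:factor} the result is a unit multiple of $\varpi^d \chi \in H^d(G_L, \mc{O}_C/p)$.

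By Lemma \ref{lemm:kummer}, $\mb{H}^d(\mc{G})$ is not almost zero. The Hochschild-Serre filtration then shows that $H^i_{et}(X_C, \mc{G})$ is not almost zero for some $i \leq d$.
\end{proof}

\end{document}
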